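\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\Sec}{\operatorname{Sec}}
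\newcommand{\ulim}{\operatorname{lim}_\omega}

\begin{document}

\title[Groups sublinearly equivalent to RAAGs]
{Groups sublinearly equivalent to right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a right-angled Artin group with finite outer automorphism group.
We prove that every finitely generated group sublinearly bi-Lipschitz
equivalent to $G$ is quasi-isometric to $G$, and hence cocompactly cubulated.
This holds even though $G$ has sublinear self-equivalences which are not
sublinearly close to any quasi-isometry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview}
A \emph{sublinear bi-Lipschitz equivalence} (SBE) is defined like a
quasi-isometry, except that the additive error may grow sublinearly with the
distance from a base point. Cornulier introduced these maps because they are
exactly the maps that induce bi-Lipschitz homeomorphisms on all asymptotic
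cones with fixed base point \cite{Cor11,Cor19}. Each rigidity problem for
quasi-isometries has a sublinear counterpart, and the first question is
whether anything new appears: \emph{given a group $G$, must a finitely
generated group SBE to $G$ be quasi-isometric to $G$?}

We answer this question for every right-angled Artin group (RAAG) with finite
outer automorphism group. This class contains the RAAG of a random graph
\cite{CF,Day}. We make no assumption on the dimension, or on the growth of the
error beyond sublinearity.

\subsection*{Background}
The following is known about the SBE classes of familiar groups.
\begin{enumerate}[label=(\roman*)]
\item A group SBE to a free group, or to a closed hyperbolic surface group, is
quasi-isometric to it \cite{Cor19}.
\item There are nilpotent groups which are SBE but not quasi-isometric, by
results of Pansu and Shalom; see \cite{Cor19}.
\item A group SBE to an irreducible lattice in a centre-free semisimple Lie
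group without compact or rank one factors is, up to finite groups, a lattice
in the same Lie group \cite{Gra}.
\item Pallier distinguished the rank one symmetric spaces up to SBE
\cite{Pal}, and Pallier and Qing distinguished a pair of right-angled Coxeter
groups \cite{PQ}.
\end{enumerate}
For hyperbolic groups in general, the question above is posed in \cite{Cor19}.
We know of no earlier description of the groups SBE to a one-ended nonabelian
RAAG.

The quasi-isometric theory of RAAGs with finite outer automorphism group is
well developed. Their quasi-isometries were analysed by Bestvina, Kleiner and
Sageev \cite{BKS} and by Huang \cite{Hua17}, and the groups quasi-isometric to
them by Huang and Kleiner \cite{HK} and by Huang \cite{Hua18}. These works
start from theorems about quasiflats, and the last two rely on quasi-actions
with uniform constants. An SBE supplies neither quasiflats nor a quasi-action.

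\subsection*{The setup}
Let $\Ga$ be a finite simplicial graph and let $G=G(\Ga)$ be its RAAG, with
the standard word metric. For a set of vertices $\La\subset\Ga$, let $G(\La)$
be the subgroup it generates. A \emph{standard flat} is a left coset
$xG(\La)$ where $\La$ is a clique, and it is a \emph{standard line} when $\La$
is a vertex. A bijection $G\to G$ is \emph{flat-preserving} if it and its
inverse carry standard flats onto standard flats. Two maps $f,f'$ are
\emph{sublinearly close} if $d(f(x),f'(x))=o(|x|)$.

We call $\Ga$ \emph{transvection-free} if it has at least two vertices and
there are no distinct vertices $v,w$ with $\lk(v)\subset\st(w)$. If $\Ga$ has
at least two vertices and $\out(G(\Ga))$ is finite, then $\Ga$ is
transvection-free \cite{Ser,Lau}.

\subsection*{Rigidity and flexibility}
Individual quasi-isometries are governed by the following theorem.

\begin{theorem}[\cite{BKS,Hua17}]\label{thm:qi}
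Suppose $\out(G)$ is finite and $G\not\cong\Z$. Every quasi-isometry $G\to G$
is at bounded distance from a flat-preserving bijection.
\end{theorem}

One might hope to reduce our problem to this theorem by approximating SBEs
with quasi-isometries. A variation on a construction from
\cite[Section 11]{BKS} shows that this is impossible.

\begin{example}\label{ex:wild}
Let $G$ be as in Theorem \ref{thm:qi} and fix a generator $v$. Each $x\in G$
is uniquely of the form $v^ny$, where the point of $\langle v\rangle$ nearest
to $y$ is $1$. Let $\tau$ be the permutation of $\Z$ exchanging $4^j$ with
$4^j+2^j$ for every $j\ge1$, and put $f_\tau(v^ny)=v^{\tau(n)}y$. This
involution is flat-preserving. For $n\neq n'$, the difference
$d(v^ny,v^{n'}y')-|n-n'|$ depends only on $y$ and $y'$. Hence $f_\tau$ is an
SBE, but not a quasi-isometry. By Theorem \ref{thm:qi} and the uniqueness in
Theorem \ref{thm:straighten} below, it is not sublinearly close to any
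quasi-isometry.
\end{example}

\subsection*{The main results}
In spite of this example, no new groups appear.

\begin{theorem}\label{thm:main}
Let $G$ be a right-angled Artin group with $\out(G)$ finite. A finitely
generated group is sublinearly bi-Lipschitz equivalent to $G$ if and only if
it is quasi-isometric to $G$.
\end{theorem}

The structure of a single equivalence is as follows.

\begin{theorem}\label{thm:straighten}
Suppose $\out(G)$ is finite and $G\not\cong\Z$. Every SBE $G\to G$ is
sublinearly close to a unique flat-preserving bijection.
\end{theorem}

Each assertion of the next corollary is known when $H$ is quasi-isometric to
$G$, by \cite{HK}, \cite{Hua17} and \cite{Hua18} respectively. It therefore
follows from Theorem \ref{thm:main}.

\begin{corollary}
Let $H$ be a finitely generated group SBE to $G=G(\Ga)$, where $\out(G)$ is
finite.
\begin{enumerate}[label=(\alph*)]
\item $H$ acts geometrically on a $\cat(0)$ cube complex.
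\item If $H$ is a RAAG, then it is isomorphic to a finite index subgroup of
$G$. If moreover $\out(H)$ is finite, then $H\cong G$.
\item If $\Ga$ has no induced $4$-cycle, and no nontrivial automorphism of
$\Ga$ fixes the star of a vertex pointwise, then $H$ is commensurable to $G$.
\end{enumerate}
\end{corollary}

\subsection*{Further results}
The first part of the proof is topological and applies to more RAAGs. A
\emph{standard line} in an asymptotic cone is a nonempty ultralimit of
standard lines.

\begin{theorem}\label{thm:cone}
Let $\Ga,\Ga'$ be transvection-free. Every homeomorphism from an asymptotic
cone of $G(\Ga)$ to an asymptotic cone of $G(\Ga')$ carries standard lines
onto standard lines, and orthogonal standard lines to orthogonal standard
lines.
\end{theorem}

It follows that an SBE between two such groups induces an isomorphism of their
extension graphs (Proposition \ref{prop:sharp}).

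\subsection*{Open questions}
Our proof of Theorem \ref{thm:main} uses the finiteness of $\out(G)$ in an
essential way, and we leave the general case open.

\begin{question}
Does Theorem \ref{thm:main} hold for every right-angled Artin group?
\end{question}

\subsection*{Discussion of the proofs}
Kleiner and Leeb recognised top-dimensional flats in asymptotic cones by local
homology \cite{KL}. Their method was carried over to mapping class groups by
Behrstock, Kleiner, Minsky and Mosher, who also studied the germs of orthants
at a point \cite{BKMM}, and to median spaces by Bowditch \cite{Bow18}. The
maximal standard flats of a RAAG have various dimensions, so we replace
top-dimensionality by injectivity on local homology. This condition appears in
the work of Huang, Kleiner and Stadler on Morse quasiflats \cite{HKS}. It lets
us treat all dimensions at once. We then use the automorphisms which invert
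generators to show that a nonstandard germ has too many mirror images to be
the image of a standard one.

Now let $H$ be SBE to $G$. The uniqueness in Theorem \ref{thm:straighten}
gives an action of $H$ on $G$ by flat-preserving bijections. As in \cite{HK},
the stabiliser of a parallel class of standard lines has a \emph{factor
action} on a copy of $\Z$. In \cite{HK} this is an action by uniform
quasi-isometries, whereas here even a single element may act like the
permutation $\tau$ of Example \ref{ex:wild}. The key step is to show that each
factor action nevertheless has virtually cyclic image. This comes from a
counting argument: $n$ distinct integers do not fit in an interval of length
$o(n)$. We then renumber all standard lines so that $H$ acts by uniformly
bi-Lipschitz maps. That renumbering lines produces another copy of $G$ is the
principle behind the coherent orderings of \cite{Hua17} and the bijective
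blow-up data of \cite{HK}.

\subsection*{Organization of the paper}
Section \ref{sec:notation} lists notation and Section \ref{sec:prelim} collects
background. Part I (Sections \ref{sec:germs}--\ref{sec:lines}) proves Theorem
\ref{thm:cone}. In Part II, Section \ref{sec:straighten} proves Theorem
\ref{thm:straighten} in a form which is uniform in families, and Section
\ref{sec:actions} deduces Theorem \ref{thm:main}. A reader willing to accept
Proposition \ref{prop:uniform} can pass from the preliminaries directly to
Section \ref{sec:actions}.

\section{Index of notation}\label{sec:notation}
\begin{itemize}
\item $\La^\perp$: the vertices adjacent to every vertex of $\La$.
\item $\Ga^e$: the extension graph, whose vertices $\la,\mu$ are called
directions (Section \ref{sec:raag}).
\item $P_\la$, $Z_\la$: the parallel set of $\la$ and its set of levels
(Section \ref{sec:raag}).
\item $\X$, $\X(\bp,\La)$: an asymptotic cone and a limit of cosets of
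$G(\La)$ (Section \ref{sec:germs}).
\item $\iota_A$, $\iota_A^{\bp}$: the reflections inverting the generators in
$A$ (Sections \ref{sec:raag} and \ref{sec:germs}).
\item $\Sec(O)$: the sector of an orthant $O$ (Section \ref{sec:sectors}).
\item $f_\sharp$, $f_*$: the maps of directions and of group elements induced
by an SBE $f$ (Section \ref{sec:straighten}).
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Sublinear equivalences}
Groups carry word metrics, and $|x|=d(1,x)$. A \emph{sublinear function} is a
nondecreasing $u:[0,\infty)\to[1,\infty)$ with $u(r)/r\to0$.

\begin{definition}
Let $L,w\ge1$ and let $u$ be sublinear. A map $f$ between finitely generated
groups is an \emph{$(L,u,w)$-equivalence} if there is a map $\bar f$ in the
opposite direction such that $|f(1)|\le w$,
\begin{align*}
d(f(x),f(y))&\le L\,d(x,y)+u(w+|x|+|y|),\\
d(\bar ff(x),x)&\le u(w+|x|),
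\end{align*}
and the same holds with $f$ and $\bar f$ exchanged. An \emph{SBE} is an
$(L,u,w)$-equivalence for some $L,u,w$.
\end{definition}

The parameter $w$ matters only for families of maps. Fix a nonprincipal
ultrafilter $\omega$. Statements about sequences, including the symbols $O$
and $o$, are understood along $\omega$. For $s_n\to\infty$, the
\emph{asymptotic cone} of $G$ is $\ulim(G,d/s_n,1)$. If $f_n$ are
$(L,u,w_n)$-equivalences and $w_n=O(s_n)$, then $\ulim f_n$ is an
$L$-bi-Lipschitz homeomorphism of cones.

\subsection{Median spaces}
We refer to \cite{CDH,Bow16,Bow18,Fio} for median spaces. The \emph{interval}
$[a,b]$ is $\{c\mid d(a,c)+d(c,b)=d(a,b)\}$, and a set is \emph{convex} if it
contains the interval between any two of its points. A \emph{$k$-box} is an
isometrically embedded product of $k$ nondegenerate compact real intervals
with the $\ell^1$ metric. The following standard facts hold in a complete
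geodesic median space, and the first two also hold in a median graph.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} A closed convex set $C$ has a $1$-Lipschitz \emph{gate map}
$\pi_C$, with $\pi_C(z)\in[z,c]$ for all $c\in C$. It maps intervals onto
intervals. If $D$ is convex and meets $C$, then $\pi_C(D)=C\cap D$.
\item\label{M2} Let $C,D$ be closed and convex, $B=\pi_C(D)$ and $a\in B$. The
convex hull of $B\cup\pi_D(C)$ is the $\ell^1$ product $B\times[a,\pi_D(a)]$.
For $z\in C$ we have $d(z,D)=d(z,B)+d(C,D)$.
\item\label{M3} The convex hull of a box is the $\ell^1$ product of the
intervals spanned by its edges at a corner. Intervals are contractible.
\item\label{M4} Every finite set lies in the vertex set of an isometrically
embedded finite $\cat(0)$ cube complex whose cells are boxes, with its
$\ell^1$ path metric.
\end{enumerate}
To obtain \ref{M4}, take the finite median algebra generated by the set,
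choose a geodesic across one edge in each parallel class of edges, transport
it to the others by gate maps, and fill in cubes using \ref{M3}.

\subsection{Right-angled Artin groups}\label{sec:raag}
The Cayley graph of $G=G(\Ga)$ is the $1$-skeleton of a finite dimensional
$\cat(0)$ cube complex, and the cosets $xG(\La)$ are convex. Each hyperplane
has a \emph{type} in $\Ga$, and crossing hyperplanes have adjacent types. If
convex sets $C_1,\dots,C_m$ have a common point, then a hyperplane separating
$z$ from their intersection separates $z$ from one of them. Thus
\begin{equation}\label{eq:helly}
d\Big(z,\bigcap_iC_i\Big)\le\sum_i d(z,C_i).
\end{equation}

A \emph{direction} is a parallel class of standard lines. The directions are
the vertices of the \emph{extension graph} $\Ga^e$ \cite{KK}; two of them are
adjacent if they are represented in a common standard $2$-flat. The union of
the lines in a direction $\la$ of type $v$ is a coset $P_\la$ of
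$G(\st v)=\langle v\rangle\times G(\lk v)$. The cosets of $G(\lk v)$ in
$P_\la$ are the \emph{levels} of $\la$, and $Z_\la$ denotes the set of levels.
Each line in $\la$ meets each level once. Each hyperplane is dual to the lines
of exactly one direction, so $d=\sum_\la d_\la$, where $d_\la$ counts the
separating hyperplanes of direction $\la$. Let $\Ga_x\subset\Ga^e$ be the set
of directions of the standard lines through $x$.

If $\Ga$ is transvection-free, the definition gives the following at once.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} No vertex is isolated, and the maximal cliques containing a
vertex $v$ intersect in $\{v\}$.
\item\label{T2} $\lk(v)^\perp=\{v\}$ for every vertex $v$.
\item\label{T3} $\bigcap_v\st(v)=\emptyset$.
\end{enumerate}

We need Huang's reconstruction theorem.

\begin{theorem}[{\cite[Section 4]{Hua17}}]\label{thm:huang}
Suppose $\out(G)$ is finite and $G\not\cong\Z$. For every automorphism $\phi$
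of $\Ga^e$ there is a unique bijection $\phi_*:G\to G$ with
$\phi(\Ga_x)=\Ga_{\phi_*(x)}$ for all $x$. It is flat-preserving, and carries
lines of direction $\la$ to lines of direction $\phi(\la)$.
\end{theorem}

For $A\subset\Ga$, let $\iota_A$ be the automorphism of $G$ which inverts the
generators in $A$ and fixes the others. It is an isometry.

\begin{lemma}\label{lem:reflection}
$d(g,\iota_Ag)=2\,d(g,G(\Ga\setminus A))$ for every $g\in G$.
\end{lemma}

\begin{proof}
Write $g=g_1g_2$, where $g_1$ is the gate of $g$ in $G(\Ga\setminus A)$. Every
geodesic word for $g_2$ begins with a letter from $A^{\pm1}$. So the possible
first letters of $\iota_Ag_2$ are the inverses of those of $g_2$. No element
can begin with both a letter and its inverse. Hence $g_2$ and $\iota_Ag_2$
have no common prefix, and their distance is $2|g_2|$.
\end{proof}

\section*{Part I: The topology of the asymptotic cone}

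\section{Germs and orthogonality}\label{sec:germs}

Let $\X=\ulim(G,d/s_n,1)$. This is a complete geodesic median space, and it is
bi-Lipschitz to a $\cat(0)$ space. A \emph{base} of $p\in\X$ is a sequence
$\bp=(p_n)$ representing $p$. Put
\[
\X(\bp,\La)=\ulim p_nG(\La).
\]
This is a convex subset, called a \emph{standard flat} if $\La$ is a clique
and a \emph{standard line} if $\La$ is a vertex. By \eqref{eq:helly},
\begin{equation}\label{eq:meet}
\X(\bp,\La)\cap\X(\bp,\La')=\X(\bp,\La\cap\La').
\end{equation}
The maps $p_ng\mapsto p_n\iota_A(g)$ converge to an isometry $\iota_A^{\bp}$
of $\X$. By Lemma \ref{lem:reflection}, its fixed set is
$\X(\bp,\Ga\setminus A)$.

\begin{lemma}\label{lem:twolines}
If the standard lines $\ulim\ell_n$ and $\ulim\ell_n'$ share two points, then
they are equal, and $\ell_n$ is parallel to $\ell_n'$.
\end{lemma}

\begin{proof}
All but $o(s_n)$ of the hyperplanes separating representatives of the two
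points are dual to both $\ell_n$ and $\ell_n'$. So these lines are parallel,
and their distance is $o(s_n)$.
\end{proof}

A \emph{germ} at $p$ means the germ of a geodesic segment issuing from $p$. It
is \emph{standard} if it lies in a standard line; the other germ at $p$ in
that line is its \emph{opposite}. Two germs at $p$ are \emph{orthogonal} if
they are the germs of the two edges of a $2$-box at a corner. Two standard
lines through $p$ are orthogonal if their germs are.

Counting hyperplanes by type gives a decomposition $d=\sum_{v\in\Ga}d_v$ into
pseudometrics on $\X$. The \emph{support} of a germ $x$ at $p$ is the set of
$v$ such that $d_v(p,\cdot)>0$ on $x\setminus\{p\}$. It is nonempty and is
preserved by the reflections.

\begin{lemma}\label{lem:split}
Let $x,y_1,\dots,y_m$ be germs at $p$, with every $y_j$ orthogonal to $x$.
There are a base $\bp$ and a set $\La\subset\Ga$ such that
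\[
x\subset\X(\bp,\La),\qquad y_1,\dots,y_m\subset\X(\bp,\La^\perp).
\]
If $x\subset\X(\bp,v)$ for a given base $\bp$ and vertex $v$, then this holds
for the given base with $\La=\{v\}$.
\end{lemma}

\begin{proof}
Choose $2$-boxes with corners $p,q,r_j,q_j$ in cyclic order, whose edges from
$p$ to $q$ and from $p$ to $q_j$ represent $x$ and $y_j$. Choose
representatives $p_n,q_n,r_{jn},q_{jn}$. Inspecting the ways a hyperplane can
split four points shows that the number of hyperplanes separating
$\{p_n,q_{jn}\}$ from $\{q_n,r_{jn}\}$ is at least
\[
\tfrac12\big(d(p_n,r_{jn})+d(q_{jn},q_n)-d(p_n,q_{jn})-d(q_n,r_{jn})\big)
=d(p_n,q_n)-o(s_n).
\]
All of these separate $p_n$ from $q_n$. Let $C_n$ be the convex hull of $p_n$
and all the $q_{jn}$, and $D_n$ that of $q_n$ and all the $r_{jn}$. Then
$d(C_n,D_n)=d(p_n,q_n)-o(s_n)$.

By \ref{M2}, the points $p_n$ and $q_{jn}$ are within $o(s_n)$ of
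$B_n=\pi_{C_n}(D_n)$. Let $p_n'$ be the gate of $p_n$ in $B_n$, and
$q_n'=\pi_{D_n}(p_n')$. These represent $p$ and $q$, because
$d(p_n',q_n)=d(C_n,D_n)+d(q_n',q_n)$. Let $\La$ be the set of types of the
hyperplanes separating $C_n$ from $D_n$. Then $q_n'\in p_n'G(\La)$, and
$B_n\subset p_n'G(\La^\perp)$ by \ref{M2}. By convexity, the base $(p_n')$ has
the required properties.

For the last assertion, start with the given base and take
$q_n\in p_n\langle v\rangle$. The hyperplanes separating $C_n$ from $D_n$ are
then dual to this line. So $\La=\{v\}$ and $p_n'\in p_nG(\st v)$. The cosets
$p_n'G(\lk v)$ and $p_nG(\lk v)$ are parallel at distance $o(s_n)$, and have
the same limit.
\end{proof}

In particular, orthogonal germs have disjoint supports.

\begin{corollary}\label{cor:split}
\mbox{}
\begin{enumerate}
\item Let $x_1,\dots,x_k$ be pairwise orthogonal germs at $p$, and let
$y_1,\dots,y_m$ be orthogonal to all of them. There are a base $\bp$ and
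disjoint, pairwise completely adjacent sets $\La_1,\dots,\La_k,\La$ with
$x_i\subset\X(\bp,\La_i)$ and $y_j\subset\X(\bp,\La)$.
\item Two orthogonal standard germs lie in a common standard flat, and the
directions of the lines defining them are adjacent in $\Ga^e$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Apply the lemma to $x_1$, and continue inside $\X(\bp,\La_1^\perp)$, which
is an asymptotic cone of $G(\La_1^\perp)$. Moving the base by $o(s_n)$ within
$p_nG(\La_1^\perp)$ does not change $\X(\bp,\La_1)$.

(2) Let $x\subset\X(\bp,v)$, and let $y$ lie in a limit of lines of direction
$\mu_n$. Since $y\subset\X(\bp,\lk v)$, some hyperplane of direction $\mu_n$
crosses $p_nG(\lk v)$. So the type of $\mu_n$ lies in $\lk(v)$, and
$P_{\mu_n}$ meets $p_nG(\lk v)$. By \eqref{eq:helly}, $p$ has a base in the
intersection. The lines through this base in the two directions span standard
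$2$-flats, and their limits contain $x$ and $y$.
\end{proof}

\begin{lemma}\label{lem:mirror}
Fix a base $\bp$ and a germ $x$ at $p$, and let $\La$ be the smallest set with
$x\subset\X(\bp,\La)$. The $2^{|\La|}$ germs $\iota^{\bp}_Ax$, for
$A\subset\La$, are distinct.
\end{lemma}

\begin{proof}
A smallest $\La$ exists by \eqref{eq:meet}. Suppose
$\iota_A^{\bp}x=\iota_B^{\bp}x$, and let $C$ be the symmetric difference of
$A$ and $B$. The isometry $\iota_C^{\bp}$ fixes $p$ and preserves $x$, so it
fixes $x$ pointwise. Thus $x\subset\X(\bp,\La\setminus C)$, and $C=\emptyset$.
\end{proof}

\section{Essential manifolds}\label{sec:essential}

Throughout this section $k\ge2$, and homology has coefficients in $\Z/2$.

\subsection{Orthants}
A $k$-box is \emph{maximal} if it is convex and contains no $k$-dimensional
face of a $(k+1)$-box. A \emph{$k$-orthant} at $p$ is the germ at $p$ of a
maximal $k$-box with a corner at $p$. It has $k$ \emph{edges}, which are
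pairwise orthogonal germs, and it is their convex hull. A convex subset of a
box is a product of subintervals. Hence two orthants at $p$ intersect in the
face spanned by their common edges. Likewise, a germ of a convex arc which
lies in an orthant is one of its edges.

\begin{definition}
A subset $\Phi\subset\X$ is an \emph{essential $k$-manifold} if it is a
topological $k$-manifold and
$H_k(\Phi,\Phi\setminus z)\to H_k(\X,\X\setminus z)$ is injective for every
$z\in\Phi$. The germ of $\Phi$ at one of its points is an \emph{essential
disc}.
\end{definition}

These notions are invariant under homeomorphisms of cones. Since $\X$ is
contractible, injectivity means that the boundary of a closed $k$-ball in
$\Phi$ is nonzero in $H_{k-1}(\X\setminus z)$ for every interior point $z$.

\begin{proposition}\label{prop:essential}
A topological $k$-manifold $\Phi\subset\X$ is essential if and only if its
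germ at every point is a finite union of $k$-orthants.
\end{proposition}

\begin{proof}
Suppose the germ of $\Phi$ at $z$ is a finite union of $k$-orthants. Let
$Q=\prod[0,a_i]$ be a maximal box representing one of them, with $z$ at the
origin. Let $\sigma$ be the open simplex of positive vectors of $\ell^1$ norm
one, and $\sigma\cup\{*\}\cong S^{k-1}$ its one-point compactification. Define
\[
g:\X\setminus z\longrightarrow\sigma\cup\{*\}
\]
by $g(q)=\pi_Q(q)/\|\pi_Q(q)\|$ if all coordinates of $\pi_Q(q)$ are positive,
and $g(q)=*$ otherwise.

This map is clearly continuous where $\pi_Q(q)\neq z$. Suppose $\pi_Q(q)=z$
and $d(q,q')<d(q,z)$. Then $[q,q']$ is disjoint from $Q$, and its gate image
is $[z,\pi_Q(q')]$. If $g(q')\ne*$, this image is a $k$-box, and by \ref{M2}
it is a face of a $(k+1)$-box. This contradicts maximality. So $g=*$ near $q$,
and $g$ is continuous.

Since $\Phi$ is a manifold, each codimension one face of its orthants at $z$
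lies in exactly two of them. The sum of these orthants, truncated at a small
radius, is therefore a cycle in $(\Phi,\Phi\setminus z)$. By \ref{M1}, $g$
sends all the orthants other than $Q$ to $*$. So $g$ has degree one on the
boundary of this cycle. This proves injectivity at $z$.

Conversely, let $\Phi$ be essential and $z\in\Phi$. Choose a closed $k$-ball
$D\subset\Phi$ and $\epsilon>0$ such that $U=\Phi\cap B(z,\epsilon)$ lies in
the interior of $D$ and $d(z,\partial D)>2\epsilon$. Triangulate $\partial D$
finely. Let $\Upsilon$ be a complex as in \ref{M4} whose vertices include $z$
and the vertices of the triangulation. The convex hull in $\Upsilon$ of the
vertices of a simplex is a contractible subcomplex, of diameter at most $k$
times the mesh. By induction on skeleta we obtain a map
$\partial D\to\Upsilon^{(k-1)}$ sending each simplex into this hull. If the
mesh is small, geodesic homotopy in the $\cat(0)$ metric joins this map to the
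inclusion outside $B(z,\epsilon)$. The resulting cycle bounds in
$\Upsilon^{(k)}$. Since $\Phi$ is essential, it follows that
$U\subset\Upsilon^{(k)}$.

Shrink $\epsilon$ so that $B(z,\epsilon)$ meets only cells containing $z$. The
intersection of an open $k$-cell with this ball is connected. The part of it
lying in $U$ is closed, and is open by invariance of domain. So it is empty or
everything. As $\Upsilon^{(k-1)}$ is nowhere dense in $U$, the germ of $\Phi$
at $z$ is that of a finite union of $k$-boxes $Q\subset\Phi$ with a corner at
$z$.

It remains to show that each such $Q$ is maximal. If $Q$ contained a
$k$-dimensional face $Q_1$ of a $(k+1)$-box, then $\partial Q_1$ would bound
the union of the other faces, which misses the interior of $Q_1$. This is
impossible. If $Q$ were not convex, then by \ref{M3} we could write
$Q=I\times Q'$, where the edge $I$ joins $a$ to $b$ and is not all of $[a,b]$.
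There would be another geodesic $I'$ from $a$ to $b$, missing some $y\in I$.
Since $[a,b]$ is contractible, $\partial Q$ would bound in
\[
(I'\times Q')\cup([a,b]\times\partial Q').
\]
This set misses $(y,y')$ for $y'$ in the interior of $Q'$, which is again
impossible.
\end{proof}

\begin{lemma}\label{lem:flat}
If $\Delta$ is a maximal clique with $k\ge2$ vertices, then every $k$-box in
$\X(\bp,\Delta)$ is maximal. In particular $\X(\bp,\Delta)$ is essential.
\end{lemma}

\begin{proof}
The flat is convex and isometric to $\R^k$ with the $\ell^1$ metric. The edges
at a corner of a $k$-box in it have disjoint supports, so they are standard,
one of each type in $\Delta$. Thus the box is convex. We may take the corner
to be $p$. By Lemma \ref{lem:split} and \eqref{eq:meet}, a germ orthogonal to
all these edges would lie in $\X(\bp,\Delta^\perp)=\{p\}$. So no such box is a
face of a $(k+1)$-box.
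\end{proof}

\subsection{Sectors}\label{sec:sectors}
Homeomorphisms need not preserve orthants, as one sees in $\R^k$. We now group
orthants into larger sets which they do preserve.

Let $O$ be a $k$-orthant at $p$ with edges $x_1,\dots,x_k$. By Corollary
\ref{cor:split}(1), choose $\bp$ and $\La_1,\dots,\La_k$ with
$x_i\subset\X(\bp,\La_i)$. The reflection $\iota^{\bp}_{\La_i}$ fixes the
edges other than $x_i$, and sends $x_i$ to a germ $x_i'\ne x_i$ with the same
support. The product
\[
D=\prod_{i=1}^k(x_i\cup x_i')
\]
is a union of $2^k$ isometric images of $O$. It is an essential disc by
Proposition \ref{prop:essential}.

Call the index $i$ \emph{branching} if the face of $O$ omitting $x_i$ lies in
at least three $k$-orthants. If $i$ is not branching, then $x_i'$ is
determined by $O$.

\begin{definition}
The \emph{sector} of $O$ is
\[
\Sec(O)=\prod_{i\text{ branching}}x_i\ \times
\prod_{i\text{ not branching}}(x_i\cup x_i').
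\]
\end{definition}

The orthants in $\Sec(O)$ are permuted transitively by reflections preserving
$\Sec(O)$. So they all have the same sector.

\begin{lemma}\label{lem:sector}
\mbox{}
\begin{enumerate}
\item Two distinct edges of a sector are either orthogonal, or standard and
opposite.
\item A homeomorphism $F$ between asymptotic cones of RAAGs carries each
sector at $p$ onto a sector at $F(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We must consider a pair $x_i,x_i'$ with $i$ not branching. Take $\La_i$
smallest. By Lemma \ref{lem:mirror}, the face omitting $x_i$ lies in at least
$2^{|\La_i|}$ orthants of dimension $k$. So $|\La_i|=1$, which is the
assertion.

(2) We first note that an essential $k$-disc containing $O$ contains
$\Sec(O)$. Indeed, it contains a second orthant along each codimension one
face of $O$. For a nonbranching index this must be the reflected orthant, and
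we may repeat the argument there.

Next, $\Sec(O)$ is an intersection of finitely many essential $k$-discs. For
each branching index $j$, choose a germ $y\notin\{x_j,x_j'\}$ which completes
the face omitting $x_j$ to a $k$-orthant. Apply Corollary \ref{cor:split}(1)
to the $x_i$ with $i\ne j$, and to the two germs $x_j,y$. The resulting
reflections give an essential disc
\[
D_j=(x_j\cup y)\times\prod_{i\ne j}(x_i\cup x_i'')
\]
containing $O$. The germs $x_i$ and $x_i''$ have the same support, which is
disjoint from that of $x_j'$. So $x_j'$ is not an edge of $D_j$. It follows
that $D\cap\bigcap_jD_j=\Sec(O)$.

Consequently $F(\Sec(O))$ is a finite intersection of essential $k$-discs, and
it is $k$-dimensional. So these discs share a $k$-orthant $O'$, and
$F(\Sec(O))\supset\Sec(O')$. For the same reason $F^{-1}(\Sec(O'))$ contains a
$k$-dimensional sector. That sector lies in $\Sec(O)$, and so equals it.
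\end{proof}

\section{Preservation of standard lines}\label{sec:lines}

In this section the defining graphs are transvection-free. Call a germ at $p$
\emph{singular} if it is one half of an arc through $p$ whose germ is an
intersection of finitely many essential discs. Such an intersection is a union
of faces of orthants, so a singular germ is an edge of an orthant.
Homeomorphisms carry singular germs to singular germs. Standard germs are
singular, by \ref{T1}, \eqref{eq:meet} and Lemma \ref{lem:flat}.

Call two singular germs \emph{linked} if they lie in a common sector. By Lemma
\ref{lem:sector}, homeomorphisms preserve this relation, and distinct linked
germs are orthogonal unless they are standard and opposite. Conversely,
orthogonal standard germs are linked, by Corollary \ref{cor:split}(2) and
Lemma \ref{lem:flat}.

For a base $\bp$ and a vertex $v$, let $\B(\bp,v)$ be the finite set of germs
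at $p$ in the lines $\X(\bp,a)$, $a\in\lk(v)$.

\begin{lemma}\label{lem:two}
A singular germ which is linked to every member of $\B(\bp,v)$, and is not
itself a member, is one of the two germs in $\X(\bp,v)$.
\end{lemma}

\begin{proof}
The set $\B(\bp,v)$ is closed under taking opposites, so the germ is
orthogonal to all its members. By Lemma \ref{lem:split} it lies in
$\X(\bp,\lk a)$ for each $a\in\lk(v)$. Now use \eqref{eq:meet} and \ref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $F:\X\to\X'$ be a homeomorphism.

\emph{Step 1: standard germs go to standard germs.}
Let $e$ be a germ at $p$ in $\X(\bp,v)$, and put $x=F(e)$ and $\B=\B(\bp,v)$.
Then $x$ is linked to $F(b)$ for every $b\in\B$. If it is not orthogonal to
some $F(b)$, then it is standard. Otherwise Lemma \ref{lem:split} gives a base
$\bq$ of $F(p)$ and a set $\La$ with
\[
x\subset\X'(\bq,\La),\qquad F(b)\subset\X'(\bq,\La^\perp)\quad(b\in\B).
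\]
This remains true when $\La$ is replaced by the smallest possible set.

For $A\subset\La$, the isometry $\iota_A^{\bq}$ fixes every $F(b)$. So
$\iota_A^{\bq}x$ is singular, and is linked and orthogonal to every $F(b)$. By
Lemma \ref{lem:two}, its preimage under $F$ is one of two germs. By Lemma
\ref{lem:mirror}, $2^{|\La|}\le2$. Hence $x$ is standard.

The same applies to $F^{-1}$, so $F$ induces a bijection between the standard
germs at $p$ and those at $F(p)$.

\emph{Step 2: opposite germs go to opposite germs.}
Let $e^+,e^-$ be opposite, and put $x=F(e^+)$ and $y=F(e^-)$. Choose $\bq$ and
a vertex $w$ with $x\subset\X'(\bq,w)$. Let $c\in\B(\bq,w)$ with $c\neq y$.
Then $F^{-1}(c)$ is standard, is linked to $e^+$, and differs from $e^+$ and
$e^-$. So it is orthogonal to $e^+$, and by Corollary \ref{cor:split}(2) also
to $e^-$. Therefore $c$ is linked to $y$.

If $y\notin\B(\bq,w)$, then $y$ is opposite to $x$ by Lemma \ref{lem:two}.
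Suppose instead that $y\in\B(\bq,w)$, of type $a\in\lk(w)$. The members of
$\B(\bq,w)$ of the other types are then orthogonal to $y$. So
$\lk(w)\subset\st(a)$, which is a contradiction.

\emph{Step 3: conclusion.}
By Steps 1 and 2, the image of a standard line $\ell$ is locally contained in
standard lines. By Lemma \ref{lem:twolines} and connectedness, it lies in a
single standard line $\ell'$. Applying this to $F^{-1}$ gives $F(\ell)=\ell'$.
Finally, the images of orthogonal standard germs are linked and not opposite,
so they are orthogonal.
\end{proof}

\section*{Part II: From sublinear equivalences to uniform actions}

\section{Straightening sublinear equivalences}\label{sec:straighten}

\subsection{The map on directions}
We write $[\ell]$ for the direction of a standard line $\ell$.

\begin{proposition}\label{prop:sharp}
Let $\Ga,\Ga'$ be transvection-free. Each SBE $f:G(\Ga)\to G(\Ga')$ induces an
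isomorphism $f_\sharp:\Ga^e\to(\Ga')^e$ with the following properties.
\begin{enumerate}
\item Sublinearly close maps induce the same isomorphism, and
$(f\circ f')_\sharp=f_\sharp\circ f'_\sharp$.
\item Let $f_n$ be $(L,u,w_n)$-equivalences and $\ell_n$ standard lines, with
$w_n+d(1,\ell_n)=O(s_n)$. Then $\ulim f_n$ carries $\ulim\ell_n$ onto a limit
of standard lines of direction $(f_n)_\sharp[\ell_n]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be an $(L,u,w)$-equivalence and $\ell=x\langle v\rangle$ a standard
line, where $x$ is the point of $\ell$ nearest to $1$. For each integer
$t\ge1$, choose a direction $\mu=\mu_t(f,\ell)$ maximising
$d_\mu(f(x),f(xv^t))$.

Consider sequences as in (2). By Theorem \ref{thm:cone}, the image of
$\ulim\ell_n$ is a standard line $\ulim\ell_n'$. If $t_n/s_n$ has a finite
positive limit, then $f_n(x_n)$ and $f_n(x_nv^{t_n})$ represent distinct
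points of this line. So the direction $[\ell_n']$ accounts for all but
$o(s_n)$ of the distance between them, which is comparable to $s_n$. Hence
\begin{equation}\label{eq:max}
\mu_{t_n}(f_n,\ell_n)=[\ell_n'].
\end{equation}
It follows that there is $t_0=t_0(L,u,\Ga,\Ga')$ such that
\[
\mu_t(f,\ell)=\mu_{t+1}(f,\ell)\quad\text{whenever}\quad
t\ge\max\{t_0,\,w+d(1,\ell)\}.
\]
Indeed, a sequence of counterexamples with $t_n\to\infty$ would contradict
\eqref{eq:max} for $s_n=t_n$. Let $f_\sharp(\ell)$ be the eventual value of
$\mu_t(f,\ell)$. Property (2) follows from \eqref{eq:max} by taking $t_n$ to
be a large multiple of $\lceil s_n\rceil$.

Now use constant sequences, and let $F$ be the limit of $f$. All the lines in
a fixed direction $\la$ have the same limit $\la_\omega$, a standard line
through the base point. By Lemma \ref{lem:twolines} and Corollary
\ref{cor:split}(2), distinct directions have distinct limits, and these are
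orthogonal exactly when the directions are adjacent. By (2),
$F([\ell]_\omega)=f_\sharp(\ell)_\omega$. Thus $f_\sharp(\ell)$ depends only
on $[\ell]$ and $F$. This gives (1). In particular $\bar f_\sharp$ is inverse
to $f_\sharp$, and both preserve adjacency by Theorem \ref{thm:cone}.
\end{proof}

\subsection{The map on points}
From now on $\out(G)$ is finite and $\Ga$ has at least two vertices. For an
SBE $f:G\to G$, let $f_*=(f_\sharp)_*$ be the flat-preserving bijection given
by Theorem \ref{thm:huang}.

\begin{proposition}\label{prop:uniform}
The assignment $f\mapsto f_*$ respects composition, and takes the same value
on sublinearly close maps. For every $L$ and $u$ there is a sublinear function
$u'$ such that
\[
d(f(x),f_*(x))\le u'(w+|x|)
\]
for every $w\geq 1$, every $(L,u,w)$-equivalence $f:G\to G$ and every
$x\in G$.
\end{proposition}

\begin{proof}
The first assertion follows from Proposition \ref{prop:sharp}(1). For the
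second, it suffices to take $(L,u,w_n)$-equivalences $f_n$, points $x_n$ and
numbers $s_n\to\infty$ with $w_n+|x_n|\le s_n$, and to show that
$y_n=(f_n)_*(x_n)$ is within $o(s_n)$ of $f_n(x_n)$.

Apply Proposition \ref{prop:sharp}(2) to each standard line through $x_n$. It
shows that $f_n(x_n)$ is within $o(s_n)$ of $P_\mu$ for every
$\mu\in(f_n)_\sharp(\Ga_{x_n})=\Ga_{y_n}$. These parallel sets are the cosets
$y_nG(\st v)$, $v\in\Ga$. By \ref{T3} they intersect in $\{y_n\}$, and
\eqref{eq:helly} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:straighten}]
The map $f_*$ is sublinearly close to $f$. Let $b$ be any flat-preserving
bijection sublinearly close to $f$. It carries standard lines onto standard
lines, and has the same limit as $f$ on the cone. So
$[b(\ell)]=f_\sharp[\ell]$ for every standard line $\ell$. Hence
$\Ga_{b(x)}=f_\sharp(\Ga_x)$ for all $x$, and $b=f_*$.
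\end{proof}

\section{Sublinear actions on RAAGs}\label{sec:actions}

\subsection{The action}
Let $H$ be finitely generated, and let $f:H\to G$ be an SBE with inverse
$\bar f$. For $h\in H$ put $f_h(x)=f(h\bar f(x))$. There are $L$, $u$ and $C$
such that every $f_h$ is an $(L,u,C|h|+C)$-equivalence. Moreover $f_hf_{h'}$
is sublinearly close to $f_{hh'}$. By Proposition \ref{prop:uniform},
\[
hx:=(f_h)_*(x)
\]
defines an action of $H$ on $G$ by flat-preserving bijections. After enlarging
$u$, it satisfies
\begin{align}
d(hx,hy)&\le L\,d(x,y)+u(|h|+|x|+|y|),\label{eq:lip}\\
d(h1,f(h))&\le u(|h|).\label{eq:orbit}
\end{align}
In particular, for each finite set $Y\subset G$ there is $c\geq 1$ such that
\begin{equation}\label{eq:norm}
c^{-1}|h|-c\le|hy|\le c|h|+c\qquad(h\in H,\ y\in Y).
\end{equation}

\begin{lemma}\label{lem:cofinite}
The action of $H$ on $G$ has finite stabilisers and finitely many orbits.
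\end{lemma}

\begin{proof}
Stabilisers are finite by \eqref{eq:norm}. Given $x$, let $h=\bar f(x)$. Then
$|h|=O(|x|)$, and $d(h1,x)=o(|x|)$ by \eqref{eq:orbit}. Applying
\eqref{eq:lip} to $h^{-1}$ gives $|h^{-1}x|=o(|x|)$. So the points of least
norm in their orbits form a bounded set.
\end{proof}

Let $H_\ell$ and $H_\la$ denote the stabilisers of a standard line $\ell$ and
of a direction $\la$. Each point lies on only finitely many standard lines. So
by Lemma \ref{lem:cofinite}, $H$ has finitely many orbits of directions,
$H_\ell$ has finitely many orbits in $\ell$, and $H_\la$ has finitely many
orbits in $P_\la$.

\begin{lemma}\label{lem:fg}
The groups $H_\la$ and $H_\ell$ are finitely generated, and $H_\ell$ is
virtually $\Z$.
\end{lemma}

\begin{proof}
Let $(K,P)$ be $(H_\la,P_\la)$ or $(H_\ell,\ell)$. Choose a finite set
$Y\subset P$ meeting every $K$-orbit, and a point $y\in Y$. Let $h\in K$ have
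large length $m$ in $H$. Join $y$ to $hy$ by a geodesic edge path
$z_0,\dots,z_N$ in $P$. Write $z_i=k_iy_i$ with $k_i\in K$ and $y_i\in Y$,
where $k_0=1$ and $k_N=h$. By \eqref{eq:norm}, all the $|z_i|$ and $|k_i|$ are
$O(m)$. By \eqref{eq:lip},
\[
d(y_i,k_i^{-1}k_{i+1}y_{i+1})=d(k_i^{-1}z_i,k_i^{-1}z_{i+1})\le L+u(O(m)).
\]
By \eqref{eq:norm} again, $|k_i^{-1}k_{i+1}|<m$ once $m$ is large enough. So
every sufficiently long element of $K$ is a product of shorter elements of
$K$, and $K$ is finitely generated.

The elements of $H_\ell$ of length at most $r$ in $H$ send $y$ into a segment
of $\ell$ of length $O(r)$. There are therefore $O(r)$ of them. So $H_\ell$ is
an infinite, finitely generated group of at most linear growth. Such a group
is virtually $\Z$ \cite{WD}.
\end{proof}

\subsection{Factor actions}
Two points of $P_\la$ lie in the same level exactly when they are joined by a
chain of standard lines in $P_\la$ of directions other than $\la$. Hence each
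$h\in H$ induces a bijection $Z_\la\to Z_{h\la}$. Following \cite{HK}, we call
the resulting action of $H_\la$ on $Z_\la$ the \emph{factor action}.

\begin{lemma}\label{lem:count}
If $h\in H_\la$ fixes one level of $\la$, then every level of $\la$ has a
finite $\langle h\rangle$-orbit.
\end{lemma}

\begin{proof}
Take $x$ in the fixed level and $y$ in any level $a$. For $0\le i\le n$,
\eqref{eq:lip} gives
\[
d_\la(x,h^iy)=d_\la(h^ix,h^iy)\le L\,d(x,y)+u(n|h|+|x|+|y|).
\]
So the levels $a,ha,\dots,h^na$ lie among $o(n)$ levels. For large $n$, two of
them coincide.
\end{proof}

\begin{lemma}\label{lem:comm}
The stabilisers of parallel standard lines are commensurable.
\end{lemma}

\begin{proof}
Any two parallel lines are joined by a chain of lines in which consecutive
members lie in a standard $2$-flat. So let $\ell,\ell'$ be parallel lines in a
standard $2$-flat $E$, and let $\mu$ be the other direction of $E$. Take
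$t\in H_\ell$ of infinite order. Only finitely many standard $2$-flats contain
$\ell$, so a power of $t$ preserves $E$, and hence $\mu$. This power fixes the
level of $\mu$ containing $\ell$. By Lemma \ref{lem:count}, a further power
fixes the level containing $\ell'$, and so preserves its intersection $\ell'$
with $E$. Thus the virtually cyclic groups $H_\ell$ and $H_{\ell'}$ have
infinite intersection.
\end{proof}

\begin{proposition}\label{prop:factor}
For every direction $\la$ there is a bijection $\beta_\la:Z_\la\to\Z$ which
conjugates the factor action of $H_\la$ to an action by uniformly bi-Lipschitz
bijections.
\end{proposition}

\begin{proof}
Choose a line $\ell$ of direction $\la$ and an element $t\in H_\ell$ of
infinite order. The group $\langle t\rangle$ acts freely on $Z_\la\cong\ell$,
with a finite number $k$ of orbits.

Let $h\in H_\la$. Since $hth^{-1}\in H_{h\ell}$, Lemma \ref{lem:comm} gives
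$ht^ph^{-1}=t^q$ for some nonzero $p,q$. Counting orbits in $Z_\la$ gives
$k|p|=k|q|$. As $H_\la$ is finitely generated, we may replace $t$ by a power,
changing $k$ accordingly, so that $\langle t\rangle$ is normal in $H_\la$.

Let $H_\la^0$ be the finite index subgroup which centralises $t$ and preserves
each $\langle t\rangle$-orbit in $Z_\la$. An element $h\in H_\la^0$ acts on
the $i$-th orbit as some power $t^{c_i}$. Then $ht^{-c_1}$ fixes a level, so
all its orbits are finite by Lemma \ref{lem:count}. Hence $c_i=c_1$ for all
$i$. Thus $\langle t\rangle$ has finite index in the image of $H_\la$ in the
permutation group of $Z_\la$.

Choose orbit representatives $a_1,\dots,a_k$ and put
$\beta_\la(t^na_i)=nk+i$. In this coordinate $t$ is translation by $k$. Every
element of $H_\la$ normalises $\langle t\rangle$, so it has the form
$m\mapsto\pm m+\theta(m)$ with $\theta$ periodic, and is bi-Lipschitz. Up to
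composition with translations, only finitely many such maps occur.
\end{proof}

\subsection{Renumbering the standard lines}
The next lemma is a version of results in \cite{Hua17,HK}. We include the
short proof.

\begin{lemma}\label{lem:renumber}
Let $\beta_\la:Z_\la\to\Z$ be arbitrary bijections, one for each direction.
Join $x,y\in G$ by an edge if they lie on a standard line, of direction $\la$
say, and the $\beta_\la$-coordinates of their levels differ by $1$. The
resulting graph $G_\beta$ is isomorphic to the Cayley graph of $G$.
\end{lemma}

\begin{proof}
For $x\in G$ and a generator $v$, let $x*v$ be the point of
$x\langle v\rangle$ whose coordinate exceeds that of $x$ by $1$. A standard
$2$-flat is the product of the sets of levels of its two directions. So these
permutations commute for adjacent generators, and they define a right action
$*$ of the group $G$ on the set $G$. It is transitive on each standard line,
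and hence transitive.

For nonzero integers $n_i$ we have
\[
x*(v_1^{n_1}\cdots v_m^{n_m})=x\,v_1^{n_1'}\cdots v_m^{n_m'}
\]
with all $n_i'$ nonzero. Whether such a sequence of syllables is reduced
depends only on $v_1,\dots,v_m$, and a nonempty reduced sequence represents a
nontrivial element \cite{Gre}. So the action is free. Its orbit map is the
required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every quasi-isometry is an SBE. Conversely, let $H$ be SBE to $G$. If
$G\cong\Z$, then $H$ is two-ended, because SBEs preserve the space of ends
\cite{Cor19}, and we are done. Otherwise consider the action of $H$ on $G$
constructed above.

Choose a representative $\la$ of each of the finitely many $H$-orbits of
directions, and take $\beta_\la$ from Proposition \ref{prop:factor}. For every
other direction $\mu$, choose $g\in H$ with $\mu=g\la$ for a representative
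$\la$, and put $\beta_\mu=\beta_\la\circ g^{-1}$. Then there is a single $L'$
such that all the maps
\[
\beta_{h\mu}\circ h\circ\beta_\mu^{-1}:\Z\to\Z\qquad(h\in H,\ \mu\in\Ga^e)
\]
are $L'$-bi-Lipschitz. Hence every $h\in H$ is $L'$-bi-Lipschitz for the path
metric $d_\beta$ of $G_\beta$.

The metric $\sup_{h\in H}d_\beta(hx,hy)$ is $H$-invariant and bi-Lipschitz
equivalent to $d_\beta$. Its balls are finite, so by Lemma \ref{lem:cofinite}
the action is proper and cobounded. By the \v{S}varc--Milnor lemma, $H$ is
quasi-isometric to $G_\beta$. By Lemma \ref{lem:renumber}, it is
quasi-isometric to $G$.
\end{proof}

\end{document}
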